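\documentclass[11pt]{article}
\usepackage{geometry,indentfirst,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{question}{Question}[section]

\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\hgt}{ht}

\title{\textsc{On dense dilations of finite sets: below the square root}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $A$ be a set of $N$ real numbers. We study Koml\'os's problem of choosing $t\in\R$ so that $tA$ is as dense as possible modulo one. The second moment method gives a dilate whose gaps are all $O(N^{-1/2})$. We prove that this exponent is not optimal: there is always a dilate whose gaps are all $O(N^{-1/2-c})$, where $c>0$ is absolute. We also show that a subset of $\F_p$ which contains a progression of length $p^{1/2-c}$ with every nonzero difference has at least $p-p^{1-c}$ elements, for all large primes $p$.
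\end{abstract}

\section{Introduction and Results}

Let $\T=\R/\Z$. For a nonempty $X\subset\T$, let $\gap(X)$ be the length of the longest open arc which misses $X$. This is twice the Hausdorff distance from $X$ to $\T$. Glasner \cite{gl} proved that $\inf_n\gap(nX)=0$ whenever $X$ is infinite. Dong \cite{do} obtained the analogue for $SL(n,\Z)$ acting on $\T^n$, by an idea which goes back to Alon and Peres \cite{ap}. If every image of a finite set has a hole, one places a bump function in each hole and averages over the acting group. The unknown positions of the holes drop out, leaving a lower bound for the number of arithmetic coincidences among the points. For other actions, see \cite{kl,bf,ks,fs}. Here we apply this idea to real dilations, where the issue is the size of the holes.

\subsection{Dilations of sets of real numbers}

For $A\subset\R$ and $t\in\R$, we regard $tA$ as a subset of $\T$.

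\begin{definition}
The {\bf gap function} is $G(N)=\sup_{A}\inf_{t\in\R}\gap(tA)$, where $A$ runs over all sets of $N$ real numbers.
\end{definition}

Konyagin, Ruzsa and Schlag \cite{krs} studied how evenly the best dilate of $A$ is distributed, a question attributed to Koml\'os. For the discrepancy they showed that the square root bound is sharp up to logarithms. For the largest gap they obtained
$$\frac{\log N}{N}\ll G(N)\ll N^{-1/2},$$
and left the true behaviour open. The upper bound is the second moment bound of \cite{ap}. Much more is known for lacunary sets \cite{st,py}, but to our knowledge the upper bound for general sets has not been improved. Our main result shows that $1/2$ is not the correct exponent.

\begin{theorem}\label{main}
There is an absolute constant $c_0>0$ such that $G(N)\ll N^{-1/2-c_0}$.
\end{theorem}

We do not determine the order of $G(N)$, and our $c_0$ is very small.

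For integer dilations of subsets of $\T$, the exponent $1/2$ is correct \cite{bp,ap}. Indeed, the Farey fractions of order $L$ form a set of size $\asymp L^2$, and none of its integer dilates meets $(0,1/L)$. By Theorem \ref{main}, every such example needs torsion.

\begin{corollary}\label{free}
Let $X\subset\T$ have $N$ points, and suppose that $X-X$ generates a torsion-free group. Then $\gap(nX)\ll N^{-1/2-c_0}$ for some integer $n$.
\end{corollary}

\subsection{Dilations modulo a prime}

The second moment method shows that any nonempty $X\subset\F_p$ has a dilate meeting every interval of length $Cp/\sqrt{|X|}$, see \cite{ap}. Even when $X$ has density $1/2$, it says nothing about intervals shorter than $\sqrt p$. Our second result goes below this length.

\begin{theorem}\label{prime}
There is an absolute constant $0<c<1/100$ with the following property. Let $p$ be a large prime, and let $K$ be an integer with $p^{1/2-c}\le K\le p^{1/2}$. Then every $f:\F_p\to[-1,1]$ of mean zero satisfies
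$$\frac1{p-1}\sum_{d\ne0}\ \max_{x\in\F_p}\Big|\frac1K\sum_{n=1}^Kf(x+nd)\Big|\le p^{-c}.$$
\end{theorem}

Taking $f=1_X-|X|/p$ gives at once

\begin{corollary}\label{dense}
If $p$ is large, $X\subset\F_p$ and $|X|>p^{1-c}$, then some dilate $jX$ with $j\neq0$ meets every interval of $\lceil p^{1/2-c}\rceil$ consecutive residues.
\end{corollary}

\subsection{Remarks about the method}

Pairwise independence alone cannot give these results. The plane $\F_q^2$ has Kakeya sets of density close to $1/2$, so there the analogue of Corollary \ref{dense} fails for lines.

Theorem \ref{prime} is proved in Section 3. We use the shifting device of Vinogradov and Burgess \cite{bu}, with the Gowers $U^3$ norm \cite{go} in place of Weil's bound. The function $f$ is replaced by a dual function built from the progressions, as in work of Peluse and Prendiville \cite{pp}.

Theorem \ref{main} does not follow directly, because a set of huge integers may collapse modulo every prime of size near $N$. To deal with this, we run the bump function argument of \cite[Theorem 4.1]{do} on two subsets at once, using the fact that they share their holes. This produces many linear relations among quadruples of points. We then show that a set with so many relations has a large subset which can be modelled by integers of moderate size.

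\section{Some abstract results}

We collect four tools, all proved by known methods. The first is a GCD sum estimate of the kind used in \cite{ap}.

\begin{proposition}\label{gcd}
Let $H,k$ be positive integers, and let $\F$ be $\R$, or $\F_p$ with $p>H^k$. If $\varphi\ge0$ is supported on a finite set $S\subset\F^\times$, then for every $\epsilon>0$,
$$\sum_{x\in\F^\times}\Big(\sum_{h=1}^H\varphi(hx)\Big)^2\ll_{k,\epsilon}|S|^{1/k}H^{1+\epsilon}\sum_x\varphi(x)^2.$$
\end{proposition}

\begin{proof}
On the dual of the discrete group $\F^\times$, put $s(\chi)=\sum_{h\le H}\chi(h)$. By Plancherel's identity and H\"older's inequality, the left side is
$$\int|\hat\varphi|^2|s|^2\le\Big(\int|\hat\varphi|^2\Big)^{1-1/k}\Big(\sup|\hat\varphi|^2\int|s|^{2k}\Big)^{1/k}.$$
Here $\sup|\hat\varphi|^2\le|S|\sum\varphi^2$. The last integral counts the integer solutions of $h_1\cdots h_k=h_1'\cdots h_k'$, so it is $O(H^{k+\epsilon})$ by the divisor bound.
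\end{proof}

The second is the ball growing argument of Awerbuch \cite{aw}.

\begin{proposition}\label{ball}
In a graph with $n\geq1$ vertices there are disjoint vertex sets, called clusters, of total size at least $n^{1-1/k}$, such that each induces a subgraph of radius at most $k$, and no edge joins two different clusters.
\end{proposition}

\begin{proof}
Let $B_r$ be the ball of radius $r$ about a vertex. For some $r<k$ we have $|B_{r+1}|\le n^{1/k}|B_r|$. Make $B_r$ a cluster, delete $B_{r+1}$ from the graph, and repeat.
\end{proof}

The third is a growth argument familiar from two-query codes, compare \cite{ds}.

\begin{proposition}\label{grow}
Let $\mathcal S$ be a family of at least $\delta n^2>0$ three-element subsets of a set of at most $n$ points, no two of which share two points. Then there are points $s_0,\dots,s_l$ and sets $\{s_0\}=V_0\subset\dots\subset V_l$, with $l\ll\delta^{-1}\log n$ and $|V_l|>\delta n/2$, such that each point of $V_i\setminus V_{i-1}$ forms a member of $\mathcal S$ with $s_i$ and a point of $V_{i-1}$.
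\end{proposition}

\begin{proof}
After repeatedly deleting points of small degree, we may assume that every point lies in at least $\delta n$ triples. Suppose $|V_{i-1}|\le\delta n/2$. Each point of $V_{i-1}$ lies in at least $\delta n/2$ triples whose other two points are outside $V_{i-1}$. So some $s_i\notin V_{i-1}$ lies in at least $\delta|V_{i-1}|$ such triples. Their third points are distinct, and adding them gives $|V_i|\ge(1+\delta)|V_{i-1}|$.
\end{proof}

The last is a quantitative Kronecker theorem, obtained by the classical kernel method. We write $\|x\|$ for the distance from $x\in\R$ to $\Z$.

\begin{proposition}\label{kron}
Let $s,y\in\R^d$ and $X\ge2$. Suppose that $\langle n,y\rangle=0$ for every $n\in\Z^d$ with $|n|_\infty\le X$ and $\langle n,s\rangle=0$. Then there is a $t\in\R$ with $\max_i\|ts_i-y_i\|\ll d(\log X)/X$.
\end{proposition}

\begin{proof}
Put $r=\lceil d\log_2(2X)\rceil$ and $M=\lfloor X/r\rfloor$. We may assume $M\ge2$. The function $k(x)=(\sin\pi Mx/(M\sin\pi x))^{2r}$ is a trigonometric polynomial of degree $r(M-1)$ with values in $[0,1]$. Its coefficients are nonnegative and sum to $1$, and the constant one is the largest. By the hypothesis, the mean over $t\in\R$ of $\prod_ik(ts_i-y_i)$ is therefore at least $(2X)^{-d}>4^{-r}$. Since $k(x)\le4^{-r}$ for $\|x\|\ge1/M$, some $t$ has $\|ts_i-y_i\|<1/M$ for all $i$.
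\end{proof}

\section{Progressions of every difference in $\F_p$}

In this section $X\lesssim Y$ means $X\le p^{O(c)}Y$, where the implied constant is absolute and $p$ is large in terms of $c$. We write $\E$ for averages, take norms with respect to uniform probability measures, and put $e_p(x)=e^{2\pi ix/p}$ and $\hat f(\xi)=\E_xf(x)e_p(-\xi x)$. For real $f$,
$$\|f\|_{U^3}^8=\E_u\sum_\xi\big|\E_xf(x)f(x+u)e_p(\xi x)\big|^4.$$
Let $h_1,\dots,h_4\in\F_p$ be distinct, and $\Lambda(f_1,\dots,f_4)=\E_{x,y}\prod_if_i(x+h_iy)$. We will use
\begin{align}
\E_{x,y}\prod_{i=1}^3f_i(x+h_iy)&=\sum_\xi\hat f_1((h_2-h_3)\xi)\hat f_2((h_3-h_1)\xi)\hat f_3((h_1-h_2)\xi),\label{three}\\
|\Lambda(f_1,\dots,f_4)|&\le\|f_1\|_{U^3}\|f_2\|_\infty\|f_3\|_\infty\|f_4\|_\infty,\label{gvn}\\
|\Lambda(f_1,\dots,f_4)|&\le\|f_1\|_{8/7}\|f_2\|_{8/3}\|f_3\|_{8/3}\|f_4\|_{8/3}.\label{hold}
\end{align}
Here (\ref{three}) is Fourier inversion, and (\ref{gvn}) is the generalized von Neumann inequality \cite[Section 11.1]{tv}. For (\ref{hold}), note that the four points are pairwise independent, and apply H\"older's inequality to the six pairs, with weight $7/24$ on each pair containing the index $1$ and weight $1/24$ on the others.

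Fix points $x_d\in\F_p$ and signs $b_d$, for $d\ne0$. Define $g$ and $\mu$ by requiring, for all $f$,
$$\E fg=\E_{d\ne0}\,b_d\,\E_{1\le n\le K}f(x_d+nd),\qquad\E f\mu=\E_{d\ne0}\E_{1\le n\le K}f(x_d+nd).$$
Then $|g|\le\mu$ and $\E\mu=1$. Our aim is to show that $g$ is close to a constant in $L^1$.

\begin{lemma}\label{shift}
Let $I$ be an interval of integers with $K\le|I|\le2K$, and let $1\le K'\le K$ be an integer. Choose $d\ne0$, $n\in I$ and $1\le k\le K'$ uniformly and independently. Then the density of $x_d+nd$ has $L^2$ norm $\lesssim1$. Moreover, for any $Y:\F_p^2\to\R$ and $q\ge2$,
$$\E|Y(x_d+nd,kd)|\lesssim(K/K')^{1/q}\|Y\|_q.$$
\end{lemma}

\begin{proof}
For fixed $d,d'$, the equation $x_d+nd=x_{d'}+n'd'$ has at most as many solutions as $nd=n'd'$ has with $|n|,|n'|\le2K$. Summing over $d,d'$ gives $O(p^2+pK^2)$ solutions. So the square of the $L^2$ norm is $O(p/K^2)\lesssim1$.

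Let $\nu$ be the density of $(x_d+nd,kd)$. We count the solutions of $(x_d+nd,kd)=(x_{d'}+n'd',k'd')$. The triple $(d,k,k')$ determines $d'$, and then determines $nk'-n'k$ modulo $p$. As $KK'\le p$, this integer has $O(1)$ possible values. Each arises from $O(K\gcd(k,k')/\max(k,k'))$ pairs $(n,n')$. Hence there are $O(pKK'\log p)$ solutions, and
$$\|\nu\|_2^2\ll\frac{p\log p}{KK'}\lesssim\frac K{K'}.$$
Finally, $\|\nu\|_{q/(q-1)}\le\|\nu\|_2^{2/q}$ because $\|\nu\|_1=1$, and we apply H\"older's inequality.
\end{proof}

In particular $\|\mu\|_2\lesssim1$. We need a better bound for the tail of $\mu$.

\begin{lemma}\label{tail}
For $1\le T\le p^{1/100}$, the set $\{\mu>T\}$ has density $\lesssim T^{-8/3}$.
\end{lemma}

\begin{proof}
Call this set $X$ and its density $\rho$. We may assume $\rho\ge p^{-1/25}$. Put
$$f=1_X-\rho,\qquad H=\lceil1/\rho\rceil,\qquad Y(x,y)=\E_{1\le h\le H}f(x+hy).$$
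Then $\|f\|_2^2\le\rho$, $|\hat f|\le\rho$, $Y\ge-\rho$ and $\E Y^2\le\rho/H\le\rho^2$.

Expand $\E Y^3$ as an average over $h_1,h_2,h_3$. The terms with all $h_i$ equal contribute at most $\rho/H^2\le\rho^3$. Those with exactly two equal vanish. By (\ref{three}), the others contribute at most
$$H^{-2}\sum_{\substack{0<|i|,|j|<H\\ i+j\ne0}}\ \sum_\xi|\hat f(i\xi)\hat f(j\xi)\hat f((i+j)\xi)|.$$
Let $S=\{|\hat f|\ge\rho^2\}$. This set is symmetric, omits $0$, and has at most $\rho^{-3}$ elements. By the Cauchy--Schwarz inequality, the terms with $i\xi\notin S$ or $j\xi\notin S$ contribute $O(\rho^3)$. In the rest, bound the third factor by $\rho$, and apply Proposition \ref{gcd} to $\varphi=|\hat f|1_S$ with $k=24$. They contribute $\lesssim H^{-2}\rho\cdot\rho^{-1/8}H\rho\le\rho^{23/8}$. So the positive part of $Y$ satisfies
$$\E Y_+^3\le\E Y^3+\rho\,\E Y^2\lesssim\rho^{23/8}.$$

Take $I=(-K,K]$ and $K'=\lfloor K/H\rfloor$. For $h\le H$ and $k\le K'$, the interval $I+hk$ contains $[1,K]$. Lemma \ref{shift} gives
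$$T\rho\le\E1_X\mu\le2\rho+2\,\E Y_+(x_d+nd,kd)\lesssim\rho+(H\rho^{23/8})^{1/3}\lesssim\rho^{5/8},$$
and the lemma follows.
\end{proof}

For $1\le T\le p^{1/100}$, put $f_T=g1_{\mu\le T}-\E(g1_{\mu\le T})$. Lemma \ref{tail} and a dyadic decomposition give
\begin{equation}\label{norms}
\|f_T\|_\infty\le2T,\qquad\|f_T\|_2\le\|f_T\|_{8/3}\lesssim1,\qquad\|f_T\|_4^4\lesssim T^{4/3}.
\end{equation}
We also have $\E\mu1_{\mu>T}\le\|\mu\|_2^2/T$. Summing geometric series shows that $|\hat g(\xi)|\ll(\log p)/K$ for $\xi\ne0$. Therefore
\begin{equation}\label{flat}
\|g-\E g-f_T\|_1\lesssim1/T,\qquad\max_\xi|\hat f_T(\xi)|\lesssim1/T.
\end{equation}

\begin{lemma}\label{unif}
For $1\le T\le p^{1/200}$, we have $\|f_T\|_{U^3}\lesssim T^{-1/24}$.
\end{lemma}

\begin{proof}
Write $f=f_T$, $V(u,\xi)=\E_xf(x)f(x+u)e_p(\xi x)$ and $w=|V|^2\overline V$. Since $|V|\le\|f\|_2^2$, Parseval's identity gives
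\begin{equation}\label{wsum}
\E_u\sum_\xi|w(u,\xi)|\le\|f\|_2^6\lesssim1,\qquad\max_u\sum_\xi|w(u,\xi)|\lesssim T^2.
\end{equation}
Put
$$G_u(x)=\sum_\xi w(u,\xi)e_p(\xi x),\qquad F(x)=\E_uf(x+u)G_u(x).$$
Then $\E fF=\|f\|_{U^3}^8$. By (\ref{norms})--(\ref{wsum}) we have $\|F\|_2\lesssim1$, $\|F\|_\infty\lesssim T$ and $|\E F|\lesssim1/T$. Also $\|g1_{T<\mu\le T^2}\|_2\lesssim T^{-1/3}$ by Lemma \ref{tail}, and $\|g1_{\mu>T^2}\|_1\lesssim T^{-2}$. Hence
$$\|f\|_{U^3}^8\lesssim|\E gF|+T^{-1/3}.$$
It suffices to show that $|\E gF|\lesssim1/T$.

Fix $d$ and put $z_n=x_d+nd$. Then $\E_nF(z_n)=\E_vf(v)\E_nG_{v-z_n}(z_n)$. Apply the Cauchy--Schwarz inequality in $v$, and expand the square with indices $n$ and $n+k$. After the substitution $u=v-z_n$, the sum over $n$ is a geometric series. We get
$$|\E_nF(z_n)|^2\lesssim\frac1{K^2}\sum_{|k|<K}\E_u\sum_{\xi,\xi'}|w(u,\xi)w(u-kd,\xi')|\min\Big(K,\frac1{\|(\xi-\xi')d/p\|}\Big).$$
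We average over $d\ne0$, and distinguish three kinds of terms.

By (\ref{wsum}), the terms with $k=0$ contribute $\lesssim T^2/K$.

The terms with $k\ne0$ and $\xi=\xi'$ contribute
$$\ll\sum_\xi\big(\E_u|w(u,\xi)|\big)^2\lesssim\max_\xi\E_u|V(u,\xi)|^2=\max_\xi\sum_\zeta|\hat f(\zeta)\hat f(\zeta+\xi)|^2\lesssim T^{-2}.$$

In the remaining terms, replace the variable $d$ by $u'=u-kd$, and put $y=(\xi-\xi')(u-u')\ne0$. Let $m_k$ be the residue of $y/k$ of least absolute value. For $p/K\le M\le p$, there are $\lesssim KM/p$ values $0<|k|<K$ with $|m_k|\le M$. Indeed, the nonzero integer $km_k\equiv y\pmod p$ then has $O(KM/p)$ possible values, and $k$ divides it. Summing over dyadic $M$ gives
$$\sum_{0<|k|<K}\min(K,p/|m_k|)\lesssim K,$$
uniformly in $y$. By (\ref{wsum}), these terms contribute $\lesssim1/K$.

Altogether $|\E gF|^2\lesssim T^2/K+T^{-2}\lesssim T^{-2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{prime}]
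Choose the $x_d$ and $b_d$ so that the left side of the theorem is the mean of the given function times $g$. It is then at most $\|g-\E g\|_1$. Let
$$H=\lfloor p^{1/24000}\rfloor,\qquad T=H^{120},\qquad Y(x,y)=\E_{1\le h\le H}f_H(x+hy).$$
We claim that
\begin{equation}\label{fourth}
\E Y^4\lesssim H^{-4/3}.
\end{equation}
Expand $\E Y^4$ as an average over $h_1,\dots,h_4$. Lemma \ref{tail} gives $\|f_T-f_H\|_{8/7}\lesssim H^{-4/3}$. So when the $h_i$ are distinct, (\ref{gvn}), (\ref{hold}) and Lemma \ref{unif} give
$$|\Lambda(f_H,f_H,f_H,f_H)|\lesssim H^3\|f_T\|_{U^3}+\|f_T-f_H\|_{8/7}\lesssim H^{-4/3}.$$
The quadruples with exactly three distinct entries have proportion $O(1/H)$. By (\ref{three}), each gives at most $\|f_H\|_4^2\|f_H\|_2\max|\hat f_H|\lesssim H^{-1/3}$. The quadruples with two distinct entries contribute $\lesssim H^{-2}$, since those with a triple entry give zero. The constant quadruples contribute $\lesssim H^{-3}H^{4/3}$. This proves (\ref{fourth}).

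Put $K'=\lfloor KH^{-7/6}\rfloor$. In the definition of $\E f_Hg$, replace $n$ by $n+hk$, and average over $h\le H$ and $k\le K'$. For each $d$, a shift changes at most $2KH^{-1/6}$ terms, all with index in $[1,2K]$. The changed terms with $|f_H|\le H^{1/8}$ cause an error $O(H^{-1/24})$. By the first part of Lemma \ref{shift} and (\ref{norms}), the others cause an error
$$\lesssim\|f_H1_{|f_H|>H^{1/8}}\|_2\lesssim H^{-1/24}.$$
The second part of Lemma \ref{shift} now yields
$$|\E f_Hg|\lesssim(H^{7/6}H^{-4/3})^{1/4}+H^{-1/24}\lesssim H^{-1/24}.$$
On $\{\mu>H\}$ we have $|f_H|\le1$, so $\big|\E f_Hg-\|f_H\|_2^2\big|\lesssim1/H$. Thus $\|f_H\|_2\lesssim H^{-1/48}$, and (\ref{flat}) gives $\|g-\E g\|_1\le p^{O(c)}H^{-1/48}$. This is at most $p^{-c}$ when $c$ is small enough.
\end{proof}

\section{Proofs}

\subsection{Proof of Theorem \ref{main}}

Let $L$ be a positive integer. Call a finite set $A\subset\R$ {\bf $L$-gapped} if $\gap(tA)\ge1/L$ for all $t\in\R$. This property passes to subsets and to affine images. Theorem \ref{main} follows from the next statement, on taking $L=\lfloor N^{1/(2-\eta)}\rfloor$.

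\begin{theorem}\label{quant}
There is an $\eta>0$ such that, for all large $L$, every $L$-gapped set has fewer than $L^{2-\eta}$ elements.
\end{theorem}

The height of a reduced fraction $u/v$ is $\max(|u|,|v|)$, and irrational numbers have infinite height. For a finite $S\subset\R$ with at least two points, let $\hgt(S)$ be the largest height of a ratio of two nonzero differences of points of $S$. The following gluing rule is seen by moving the two common points to $0$ and $1$: for $X\ge4$, a union of sets of height at most $X$, all containing the same two points, has height at most $X^5$.

Sets of moderate height are covered by Section 3. Put $c_1=c/2$.

\begin{proposition}\label{low}
If $L$ is large, $A$ is $L$-gapped and $\hgt(A)\le\exp(L^{c_1})$, then $|A|<L^{2-c_1}$.
\end{proposition}

\begin{proof}
Otherwise we may assume that $|A|=N=\lceil L^{2-c_1}\rceil$ and $0,1\in A$. Choose a random prime $p\in[L^{2+c_1},2L^{2+c_1}]$. It divides the denominator of a given element, or the numerator of a given nonzero difference, with probability $O(L^{-2}\log L)$. The expected number of such events is $o(N)$. So for some $p$, a subset $A_0$ of size at least $N/2$ has a common denominator $D$ prime to $p$, and $DA_0$ maps injectively onto a set $X\subset\F_p$. We have $|X|/p\ge L^{-c}/4>p^{-c}$. Taking $t=jD/p$ shows that every $jX$ misses at least $p/L-1>\sqrt p$ consecutive residues. This contradicts Corollary \ref{dense}.
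\end{proof}

A {\bf relation} consists of distinct reals $a_1,\dots,a_4$ and integers $0<|m_i|\le4L$ such that
$$\sum m_i=0,\qquad\sum m_ia_i=0.$$
Its {\bf faces} are the three-element subsets of $\{a_1,\dots,a_4\}$. It is primitive if $\gcd(m_1,\dots,m_4)=1$, and it has size $h$ if $h$ is the power of two with $h\le\max|m_i|<2h$. It is a $(B,C)$-relation if $a_1,a_2\in B$ and $a_3,a_4\in C$.

\begin{lemma}\label{many}
Let $B,C$ be disjoint subsets of an $L$-gapped set, with $L^{1.9}\le|B|,|C|\le L^2$ and $L$ large. Then the number of $(B,C)$-relations is $\gg|B|^2|C|^2/L$.
\end{lemma}

\begin{proof}
For any arc $I$ and integer $M\ge1$, Selberg's construction gives a real trigonometric polynomial of degree at most $M$ which lies below $1_I$ and has integral $|I|-1/(M+1)$, see \cite[Chapter 1]{mo}. Take $I=(-1/(4L),1/(4L))$ and $M=4L$, and divide by the integral. The resulting $\phi$ has mean $1$, satisfies $|\hat\phi|\le3$, and is nonpositive outside $I$. Put
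$$Z_B(t,y)=\sum_{a\in B}(\phi(ta-y)-1),$$
and define $Z_C$ in the same way. For each $t$, some open arc of length $1/L$ misses both $tB$ and $tC$. For $y$ in its middle half, $Z_B\le-|B|$ and $Z_C\le-|C|$. Hence
$$\int_\T Z_B^2Z_C^2\,dy\ge\frac{|B|^2|C|^2}{2L}.$$
Expand in Fourier series and take the mean over $t\in\R$. This gives the lemma, except that $a_1=a_2$ or $a_3=a_4$ is allowed.

If $a_1=a_2$, then $m_3(a_3-a_1)+m_4(a_4-a_1)=0$. For fixed $a_1$ this has $O(L^{3.1})$ solutions, by Proposition \ref{gcd} applied to the indicator of $\pm(C-a_1)$. There are $O(L^3)$ choices of $(a_1,m_1)$, and $m_2$ is then determined. The case $a_3=a_4$ is symmetric. The total $O(L^{6.1})$ is negligible, since $|B|^2|C|^2/L\ge L^{6.6}$.
\end{proof}

Now let $0<\eta<c_1/4$. In this section $X\lesssim Y$ means $X\le L^{O(\eta)}Y$, where the implied constant is absolute and $L$ is large in terms of $\eta$. In particular, a nonzero integer of size $L^{O_\eta(1)}$ has $\lesssim1$ divisors. Put
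$$k=\lceil1/\eta\rceil,\qquad Q=2(12L)^{2k+2}.$$
A relation has {\bf rank} $1$ if $\hgt\{a_1,a_2,a_3\}\le Q$, and rank $2$ otherwise. In rank $1$, solving for $a_4$ gives $\hgt\{a_1,\dots,a_4\}\le24LQ\le Q^2$. The next lemma bounds the number of relations in terms of the number of faces.

\begin{lemma}\label{count}
Let $\mathcal R$ be a nonempty set of primitive relations of rank $r$ and size $h$ among at most $L^2$ points. Suppose that they have at most $T$ faces in all, and write $|\mathcal R|=\theta Th^{3-r}$. Then the following hold.
\begin{itemize}
\item[(1)] $\theta\lesssim1$.
\item[(2)] There is $\mathcal R'\subset\mathcal R$ with $|\mathcal R'|\gtrsim|\mathcal R|$ such that each face belongs to $\lesssim\theta^{-2}h^{3-r}$ members of $\mathcal R'$.
\item[(3)] If a prime $p(a)\ge D$ is assigned to each point $a$, and $p(a_1)\mid m_1$ throughout $\mathcal R$, then $\theta^3\lesssim1/D$.
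\end{itemize}
\end{lemma}

\begin{proof}
{\it Step 1: coordinates.} After passing to a subfamily of size $\gtrsim|\mathcal R|$, we attach to each relation points $x_1,\dots,x_4\in\Q^r$ of height $L^{O_\eta(1)}$, with $\sum m_ix_i=0$. Any three of them will span $\Q^r$ affinely. Moreover, three of the $a_i$ will determine the corresponding $x_i$, up to a common translation and scaling.

If $r=1$, take $x_i=(a_i-a_1)/(a_2-a_1)$.

If $r=2$, join two relations when they share a face, and apply Proposition \ref{ball}. As $|\mathcal R|\le L^{13}$, the clusters contain $\gtrsim|\mathcal R|$ relations. Let $e_1,e_2,e_3$ be the first three points of the central relation of a cluster. By induction on $s$, the four points of a relation at distance $s$ from the centre have the form
$$(n_1e_1+n_2e_2+n_3e_3)/q,\qquad n_1+n_2+n_3=q,$$
with a common $q\ne0$ and integers $|q|,|n_i|\le(12L)^{s+1}$. Here each new point is obtained by solving the relation for it. If one real number had two such expressions with different vectors $n/q$, then subtracting them would give $\hgt\{e_1,e_2,e_3\}\le Q$, which is false. So $x=(n_1/q,n_2/q)$ is well defined within the cluster, and satisfies its relations. Since all $m_i\ne0$, affine independence passes from one face of a relation to the others. Finally, each face belongs to only one cluster.

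{\it Step 2: a congruence.} Define the content of a finite set of at least two points of $\Q^r$ to be the largest rational $\gamma>0$ such that all differences lie in $\gamma\Z^r$. For a given relation, let $v_j$ be the content of $\{x_i:i\ne j\}$ divided by that of $\{x_1,\dots,x_4\}$.

Translate and scale so that the four points are integral and have content $1$. No prime divides two of the $v_j$, since all four points would be congruent modulo it. For $i\ne j$ we have $m_j(x_j-x_i)\equiv0\pmod{v_j}$, while $x_j-x_i$ is nonzero modulo each prime factor of $v_j$. So $u_j=m_j/v_j$ is an integer.

We now see what a face says about the $u_i$, taking the face $\{x_1,x_2,x_3\}$ for definiteness. Normalize anew so that $x_1=0$ and this face has content $1$. The face omitting $x_i$ then has content $v_i/v_4$. As $v_i$ is prime to $v_4$, we get
$$x_l\equiv x_{l'}\pmod{v_i}\qquad\text{when }\{i,l,l'\}=\{1,2,3\}.$$
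So the face leaves $\lesssim1$ choices for $(v_1,v_2,v_3)$. Given these, fix $z\in\Z^r$ with $z\equiv x_l\pmod{v_i}$ for all distinct $i,l\le3$, and put
$$b_i=v_i\Big(1,\frac{x_i-z}{v_1v_2v_3}\Big),\qquad1\le i\le4.$$
Clearly $\sum u_ib_i=0$ and $b_1,b_2,b_3\in\Z^{r+1}$. The vector $b_4$ is integral too, since $v_4(x_4-z)=v_4(x_4-x_l)+v_4(x_l-z)\in v_i\Z^r$ for distinct $i,l\le3$.

The matrix $(b_1,b_2,b_3)$ has rank at least $2$ modulo every prime $p$. If $p\nmid v_1v_2v_3$, this holds because $x_1,x_2,x_3$ are not all congruent. If, say, $p\mid v_1$, then $z\equiv x_2\equiv x_3\not\equiv x_1$. So $b_1$ is nonzero modulo $p$ with first entry zero, while the first entry of $b_2$ is nonzero. Put $n=|u_4|$. By the Smith normal form, the order of the group
$$W=\{w\in(\Z/n\Z)^3:w_1b_1+w_2b_2+w_3b_3=0\}$$
divides $n$. This group contains $(u_1,u_2,u_3)$, and depends only on the face, $v_1,v_2,v_3$ and $n$.

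There are $\lesssim h^{2-r}$ choices for $u_4$. For $r=1$ this is trivial. For $r=2$, the vector $(u_1,\dots,u_4)$ is primitive, so by Cramer's rule $u_4$ divides $\det(b_1,b_2,b_3)$, a nonzero integer of size $L^{O_\eta(1)}$.

{\it Step 3: counting.} Pass to a family $\mathcal R'$ of size $\gtrsim|\mathcal R|$ on which $U_i\le|u_i|<2U_i$, for fixed numbers $U_i$. Put $U=\max U_i\le2h$. We claim that for $i\ne j$, the number of members of $\mathcal R'$ with prescribed points $a_l$, $l\ne j$, is
\begin{equation}\label{deg}
\lesssim h^{2-r}U_i(U/U_j)^2.
\end{equation}
Say $j=4$, and fix $v_1,v_2,v_3,u_4$. Let $e$ be the order of the kernel of the $i$th coordinate map on $W$. Its image has order dividing $n/e$, so $e\mid u_i$. As $u_i\ne0$, there are $O(U_i/e)$ choices for $u_i$. There are then $e$ choices for the other two coordinates modulo $n$, each with $O((U/U_4)^2)$ lifts. These data determine $m_1,m_2,m_3$, and hence the relation. This proves (\ref{deg}).

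Take $j$ with $U_j$ largest and $i\ne j$ with $U_i$ smallest. Summing (\ref{deg}) over the faces gives $\theta h\lesssim\min U_i\le2h$. This proves (1). It also shows that $U/U_j\lesssim1/\theta$ for every $j$, so (2) follows from (\ref{deg}).

For (3), primitivity gives an index $j\ne1$ with $p(a_1)\nmid m_j$. For each such $j$, repeat the proof of (\ref{deg}) with $i=1$, noting that the face determines $p=p(a_1)$. If $p\mid v_1$, then $U_1\le2h/D$. Otherwise $p\mid u_1$, and since $e\mid u_j$, we even have $pe\mid u_1$. In both cases there are $O(h/(De))$ choices for $u_1$. Summing over the faces gives $\theta\lesssim\theta^{-2}/D$.
\end{proof}

Comparing Lemmas \ref{many} and \ref{count} gives the structure we need.

\begin{proposition}\label{struct}
There is an absolute constant $C_1\ge1$ such that the following hold for $0<\eta<c_1/4$, $L$ large in terms of $\eta$, and every $L$-gapped set $A$ with $L^{2-\eta}\le|A|\le L^2$.
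\begin{itemize}
\item[(1)] There are $d\le L^{C_1\eta}$ and $s\in\R^d$ such that at least $L^{2-C_1\eta}$ elements of $A$ have the form $\langle n,s\rangle/q$, where $n\in\Z^d$, $q\in\mathbb N$ and $|n|_\infty,q\le\exp(L^{C_1\eta})$.
\item[(2)] Assign to each $a\in A$ a prime $p(a)\ge L^{C_1\eta}$ and a set $E(a)\subset A$ of size at most $L^{2-C_1\eta}$. Then some relation in $A$ has $p(a_1)\nmid m_1$ and $a_2,a_3,a_4\notin E(a_1)$.
\end{itemize}
\end{proposition}

\begin{proof}
Call a triple collinear if its height is at most $Q^2$. For distinct $a,b\in A$, let $\ell(a,b)$ be the union of the collinear triples in $A$ which contain $a$ and $b$. When nonempty, it has height at most $Q^{10}$.

Let $\beta=C_0\eta$, where the absolute constant $C_0$ is chosen below. Remove from $A$ disjoint sets $S_1,\dots,S_J$ of size $\lceil L^{1+\beta}\rceil$ and height at most $Q^{10}$, for as long as possible. Then $J\le L^{1-\beta}$. We choose disjoint sets $B,C\subset A$ of size at least $L^{2-3\eta}$ as follows.

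{\it Case 1: at least half of $A$ remains.} Divide the remainder evenly into $B$ and $C$. Every pair lies in at most $L^{1+\beta}$ collinear triples of $B\cup C$.

{\it Case 2: less than half remains.} Join $S_i$ to $S_j$ if some set of height at most $Q^{50}$ meets each of them in at least two points, and apply Proposition \ref{ball}. By repeated gluing, the union of the sets in a cluster has height $L^{O_\eta(1)}$. By Proposition \ref{low}, it has fewer than $L^{2-c_1}$ points. Together the clusters have at least $L^{2-2\eta}/2$ points, so we can form $B$ and $C$ from whole clusters.

In this case, let $\{a,a',b\}$ be collinear, with $a,a'\in B$ and $b\in C$. The set $\ell(a,a')\cup\ell(a,b)$ has height at most $Q^{50}$. It cannot have more than $J$ points in each of $B$ and $C$, as this would give an edge between clusters. So $|\ell(a,a')\cap C|\le J$ or $|\ell(a,b)\cap B|\le J$. There are thus at most $2L^4J$ such triples. By symmetry, at most $4L^{5-\beta}$ collinear triples of $B\cup C$ meet both $B$ and $C$.

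From now on we consider only $(B,C)$-relations. There are $\gtrsim L^7$ of them, by Lemma \ref{many}, and all their faces meet both $B$ and $C$. Each is a positive multiple of a primitive relation, and a primitive relation of size $h$ has at most $4L/h$ such multiples. In Case 2, Lemma \ref{count}(1) shows that $\lesssim L^{7-\beta}$ relations have rank $1$. No implied constant so far depends on $C_0$. Fix $C_0$ so large that, in Case 2, the relations of rank $1$ are a minority, and discard them. Rank $1$ now occurs only in Case 1, and $L^\beta\lesssim1$.

The relations of rank $r$ have at most $T_r$ faces, where $T_1=L^{5+\beta}$ and $T_2=L^6$. Note that $T_rh^{3-r}\lesssim L^6h$. By the pigeonhole principle we have the following.
\begin{itemize}
\item[($*$)] Take any family containing a quarter of the relations. Among the underlying primitive relations there is a set $\mathcal R$, of one rank $r$ and one size $h$, with $|\mathcal R|\gtrsim L^6h$. Lemma \ref{count} applies to it with $T=T_r$ and $\theta\gtrsim1$.
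\end{itemize}

(1) Apply ($*$) to the family of all relations, and take $\mathcal R'$ from Lemma \ref{count}(2). If $r=2$, each face lies in $\lesssim h$ members of $\mathcal R'$. We can greedily choose $\gtrsim L^6$ members, no two with a common face. Of these, $\gtrsim L^4$ have the same fourth point $a^*$, and we let $\mathcal S$ consist of their triples $\{a_1,a_2,a_3\}$. If $r=1$, then $\mathcal R'$ has $\gtrsim L^6/h\gtrsim L^5$ faces. They are collinear, so each pair lies in $\lesssim L$ of them. We greedily choose a family $\mathcal S$ of $\gtrsim L^4$ faces, no two with a common pair, and put $a^*=0$.

In both cases Proposition \ref{grow} applies to $\mathcal S$, with $n=L^2$ and $\delta\gtrsim1$. It gives $l\lesssim1$ and $|V_l|\gtrsim L^2$. Each $x'\in V_i\setminus V_{i-1}$ satisfies
$$qx'=n_1x+n_2s_i+n_3a^*,$$
with $x\in V_{i-1}$, $q\ne0$, and integer coefficients of size at most $2Q^2$. By induction, each element of $V_l$ is a rational combination of $s_0,\dots,s_l,a^*$, with denominator and numerators at most $(6Q^2)^l\le\exp(L^{O(\eta)})$. This proves (1).

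(2) It suffices to show that, for large $C_1$, each of the following conditions holds for less than a quarter of the relations.
\begin{itemize}
\item[(a)] Some $a_i$ with $i\ne1$ lies in $E(a_1)$.
\item[(b)] $p(a_1)$ divides the first coefficient of the underlying primitive relation.
\item[(c)] $p(a_1)$ divides all four coefficients.
\end{itemize}
In rank $r$, only $\lesssim L^{-C_1\eta}T_r$ faces contain a pair $\{a,b\}$ with $b\in E(a)$. If (a) held for a quarter of the relations, then ($*$) and Lemma \ref{count}(2) would give $L^6h\lesssim L^{-C_1\eta}L^6h$, which is false for large $C_1$. For (b), use ($*$) and Lemma \ref{count}(3) in the same way. For (c), there are $\lesssim L^6h$ primitive relations of size $h$, by Lemma \ref{count}(1). Each has at most $4L^{1-C_1\eta}/h$ multiples satisfying (c), for a total of $\lesssim L^{7-C_1\eta}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{quant}]
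Let $\eta$ be a small absolute constant, and put $\kappa=2C_1\eta$. Suppose that $L$ is large and $A$ is $L$-gapped, with $L^{2-\eta}\le|A|\le L^2$. Proposition \ref{struct}(1) gives $d\le L^\kappa$, $s\in\R^d$, and a set $A'\subset A$ of size at least $2L^{2-\kappa}$, whose elements are
$$a=\langle n_a,s\rangle/q_a,\qquad|n_a|_\infty,\ q_a\le\exp(L^\kappa).$$
We first find a common denominator for most of them, and then replace $s$ by an integer vector.

Let $V(X)\subset\Q^d$ be the span of the $n\in\Z^d$ with $|n|_\infty\le X$ and $\langle n,s\rangle=0$. Put $R_0=\exp(L^{(C_1+3)\kappa})$. By counting dimensions, there is an $R\in\{R_0,R_0^2,\dots,R_0^{d+1}\}$ with $V(R)=V(RR_0)$. Call this space $V$. Let $x_a$ and $\Gamma$ be the images of $n_a/q_a$ and $\Z^d$ in $\Q^d/V$. The $x_a$ are distinct, because $s$ is orthogonal to $V$. Every relation in $A'$ also holds for the $x_a$, since clearing denominators gives an integer vector orthogonal to $s$ of size at most $16L\exp(4L^\kappa)\le R$.

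Let $q_a'$ be the order of $x_a$ modulo $\Gamma$, which divides $q_a$. Call a prime rare if it is at least $L^{C_1\kappa}$ and divides $q_a'$ for at most $L^{2-C_1\kappa}$ elements $a\in A'$. Suppose that $q_a'$ has a rare prime factor $p(a)$ for at least half of the $a\in A'$. Apply Proposition \ref{struct}(2) to these elements, with $\kappa$ in place of $\eta$, and with $E(a)=\{b:p(a)\mid q_b'\}$. We obtain a relation in which the order of $m_1x_{a_1}$ modulo $\Gamma$ is divisible by $p(a_1)$, while the orders of the other three terms are not. This is impossible.

So there is a set $A''\subset A'$ of size at least $L^{2-\kappa}$ on which $q_a'$ has no rare prime factor. Each $q_a'$ has at most $2L^\kappa$ prime factors, so at most $3L^{(C_1+1)\kappa}$ primes are not rare. Hence
$$D=\operatorname{lcm}\{q_a':a\in A''\}\le\exp(3L^{(C_1+2)\kappa}).$$
For $a\in A''$, choose $w_a\in\Z^d$ with $w_a-Dn_a/q_a\in V$. The space $V$ has a basis of integer vectors of size at most $R$. Subtracting an integer combination of them, we can arrange that
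$$Da=\langle w_a,s\rangle,\qquad|w_a|_\infty\le D\exp(L^\kappa)+dR\le2dR.$$

By Cramer's rule, $V^\perp$ has a basis of integer vectors of size at most $(dR)^d$. Let $s'$ be a combination of them with independent uniform coefficients in $\{1,\dots,L^4\}$. For $a\ne b$ we have $w_a-w_b\notin V$, so $\langle w_a-w_b,s'\rangle=0$ with probability at most $L^{-4}$. We can therefore fix $s'$ so that
$$A^*=\{\langle w_a,s'\rangle:a\in A''\}\subset\Z$$
has $|A''|$ elements. Its height is at most $\exp(L^{O(\eta)})$.

Finally, $A^*$ is $2L$-gapped. Indeed, let $t'\in\R$, and apply Proposition \ref{kron} with $y=t's'$ and $X=RR_0$. It gives a $t$ such that, for all $a\in A''$,
$$\|tDa-t'\langle w_a,s'\rangle\|\ll d^2R\cdot\frac{d\log(RR_0)}{RR_0}.$$
For large $L$ the left side is thus at most $1/(4L)$. Since $tDA''$ misses an open arc of length $1/L$, the set $t'A^*$ misses its middle half.

We have found a $2L$-gapped set of size at least $L^{2-O(\eta)}$ and height at most $\exp(L^{O(\eta)})$. For $\eta$ small enough, this contradicts Proposition \ref{low}.
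\end{proof}

\subsection{Proof of Corollary \ref{free}}

Translate $X$ so that it contains $0$. It then generates a free abelian group. Lift a basis to real numbers $\theta_1,\dots,\theta_d$, and use it to lift $X$ to a set $A\subset\Z\theta_1+\dots+\Z\theta_d$. Theorem \ref{main} gives a $t$ with $\gap(tA)\ll N^{-1/2-c_0}$. The numbers $1,\theta_1,\dots,\theta_d$ are linearly independent over $\Q$. By Kronecker's theorem, there are integers $n$ for which $(n\theta_i)_i$ is arbitrarily close to $(t\theta_i)_i$ in $\T^d$. Then $nX$ is arbitrarily close to $tA$. \qed

\section{Concluding remarks}

All the constants above are effective, and we have not tried to optimize them. Our argument only works near the square root threshold, where the lower bound of Lemma \ref{many} almost meets the upper bound of Lemma \ref{count}. It leaves open the rest of the problem in \cite{krs}.

\begin{question}
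Is $G(N)=N^{-1+o(1)}$?
\end{question}

For the Legendre symbol, Theorem \ref{prime} is a character sum estimate beyond the P\'olya--Vinogradov range. An extension to $K=p^\epsilon$ would imply Vinogradov's conjecture on the least quadratic nonresidue. The range of Burgess's theorem \cite{bu} suggests a more modest goal.

\begin{question}
Let $\epsilon>0$. Does Theorem \ref{prime} hold for $p^{1/4+\epsilon}\le K\le p^{1/2}$, with a power saving depending on $\epsilon$?
\end{question}

\end{document}
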